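\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{braidthm}{Theorem \ref{braid}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}

\title{Bounded orbits and Nielsen realization for normal subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a normal subgroup of the mapping class group of a closed surface of genus $g$. We prove that one element of small support prevents $N$ from being realized by homeomorphisms. It is enough that the element be supported in a one-holed subsurface of genus $2k\le g/4$ and not be a power of the boundary twist. Thus for $g\geq 8$ no term of the Johnson filtration can be realized, even virtually. Some restriction on the support is necessary.

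The method also shows that the pure braid group on at least $11$ strands cannot be realized by homeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$. A subgroup of the mapping class group $\Mod(\Sigma)$ is \emph{realizable} if the projection $\Homeo^+(\Sigma)\to\Mod(\Sigma)$ has a homomorphic section over it. Kerckhoff's theorem \cite{Ke} says that finite subgroups are realizable, and the generalized Nielsen realization problem \cite{MT} asks which infinite subgroups are. We study this problem for normal subgroups.

Morita \cite{Mo} showed that in large genus $\Mod(\Sigma)$ does not lift to $C^2$ diffeomorphisms. Markovic \cite{Mk} and Markovic--\v{S}ari\'c \cite{MS} showed that it does not lift to homeomorphisms, and Chen \cite{Ch1} did the same for braid groups. These arguments for homeomorphisms depend on torsion. The work closest to ours is that of Chen--Markovic \cite{CM} on the Torelli group and of Chen \cite{Ch2} on the pure braid group. They treat torsion-free groups, using relations among Dehn twists, but assume that the homeomorphisms preserve area.

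Realizability passes to subgroups, so obstructions become harder to find as the group becomes smaller. A normal subgroup may contain neither torsion nor any power of a Dehn twist, as happens for the deep terms of the Johnson filtration. Our main theorem needs neither, and assumes no invariant measure. Its only hypothesis is an element of small support, a condition of the kind used by Brendle--Margalit \cite{BM} to determine automorphism groups.

\begin{theorem}\label{main}
Let $\Sigma$ be closed of genus $g\geq 8k$, where $k\geq1$, and let $N$ be a normal subgroup of $\Mod(\Sigma)$. Suppose that some element of $N$ is supported in a subsurface of genus $2k$ with one boundary component, and is not a power of the twist about that boundary. Then $N$ is not realizable. Neither is any subgroup of $\Mod(\Sigma)$ that contains a positive power of each element of $N$.
\end{theorem}

The \emph{Johnson filtration} consists of the kernels of the outer actions of $\Mod(\Sigma)$ on the lower central quotients of $\pi_1\Sigma$. Its first term is the Torelli group, and each term contains a term of the derived series of the Torelli group. The twists about two intersecting separating curves in a one-holed surface of genus $2$ generate a free subgroup of rank two of the Torelli group, and all of its derived subgroups are nonabelian. So the case $k=1$ gives the following.

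\begin{corollary}
For $g\geq8$, no finite index subgroup of any term of the Johnson filtration, or of the derived series of the Torelli group, is realizable. The same holds for the normal closure of any nontrivial power of a nonseparating Dehn twist.
\end{corollary}

The hypothesis on supports cannot be dropped, as we explain in Section \ref{sharp}. We do not know the best ratio of $g$ to $k$.

In Section \ref{braids} we apply the same method in genus zero. For $n\geq11$ this removes the assumption of area preservation from \cite{Ch2}.

\begin{theorem}\label{braid}
For $n\geq 11$, no finite index subgroup of the pure braid group $P_n$ is realizable by homeomorphisms of the disc with $n$ marked points.
\end{theorem}

\section{Proof of Theorem \ref{main}}

The central step adapts an idea of Mann \cite{Ma}, who builds on Calegari \cite{Ca}. If a group of planar homeomorphisms has uniformly bounded orbits on a set, then the translates of that set determine an invariant domain, and the bound forces the group to fix a prime end. Mann needs a nonwandering hypothesis to pass from a fixed prime end to a fixed point. We need only the prime ends, but we have to prove the uniform bound. We use it to construct a strip inside which two given lines must cross. The contradiction is that infinitely many disjoint strips have this property.

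We allow $\Sigma$ to have punctures until further notice, for use in Section \ref{braids}. Write $\Sigma=\HH/\pi$, with a hyperbolic metric of finite area. Suppose that $\Gamma<\Mod(\Sigma)$ is realized, and identify it with a group of homeomorphisms. A lift to $\HH$ of an element of $\Gamma$ extends to the circle at infinity and is determined by the automorphism of $\pi$ that it induces. Through this automorphism it acts on lifts of isotopy classes of curves, arcs and subsurfaces.

Subsurfaces are compact, connected and $\pi_1$-injective. A mapping class is \emph{supported} in a set if it has a representative equal to the identity elsewhere; nothing is assumed about the support of its realization. Let $\wt Y$ be a lift of a subsurface $Y$, with nonabelian stabilizer $\pi_{\wt Y}$. An element supported off $Y$ has a unique lift commuting with $\pi_{\wt Y}$, and we call this lift \emph{trivial on $\wt Y$}. We call $Y$ \emph{active} if some $\phi\in\Gamma$ is supported in $Y$ and is pseudo-Anosov there.

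Our first lemma provides bounded orbits. It plays the role of the minimal decompositions of \cite{Mk,CM}, and its proof uses the global shadowing construction of Handel \cite{Ha} and Fathi \cite{Fa}.

\begin{lemma}\label{regions}
To each such pair $(\wt Y,\phi)$ one can assign, equivariantly under lifts of elements of $\Gamma$, a connected open $\pi_{\wt Y}$-invariant set $M(\wt Y,\phi)\subset\HH$ with the following properties.
\begin{enumerate}
\item[(a)] If $K\subset M(\wt Y,\phi)$ is compact, then $\bigcup_t tK$ is bounded, where $t$ runs over the lifts trivial on $\wt Y$ of all elements of $\Gamma$ supported off $Y$.
\item[(b)] If $Y$ and $Y'$ are disjoint, then $M(\wt Y,\phi)\cap M(\wt Y',\phi')=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu^\pm$ be the invariant measured geodesic laminations of $\phi$, and isotope $Y$ to contain them in its interior. Let $d^\pm(z,z')$ be the mass that the lift of $\mu^\pm$ gives to the geodesic segment $[z,z']$, and put $d=d^++d^-$. These are continuous $\pi$-invariant pseudometrics. They vanish on each component $Z$ of the preimage of $\Sigma\setminus Y$, so we may treat such a $Z$ as a single point. Because the two laminations fill $Y$, distinct components are at $d$-distance at least some $\eta>0$, and a geodesic ray of finite $d$-length converges to a limit point of some $Z$.

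Let $\lambda>1$ be the dilatation and $\wt\phi$ a lift. With suitable labels, $\wt\phi^{\pm1}$ multiplies $d^\pm$ by $\lambda$ up to a bounded additive error. Indeed, it induces a homothety of the dual tree, and two equivariant maps from $\HH$ to that tree which agree near the cusps are a bounded distance apart. For the same reason, a lift of an element supported off $Y$ preserves $d^\pm$ up to a bounded error. Hence the limits
\[
D^\pm(z,z')=\lim_{n\to\infty}\lambda^{-n}d^\pm(\wt\phi^{\pm n}z,\wt\phi^{\pm n}z')
\]
are uniform, and $D^\pm-d^\pm$ is bounded. The same formula defines $D^\pm(z,Z)$, and gives $D^\pm(Z,Z')=d^\pm(Z,Z')$. Put $D=D^++D^-$ and $\nu(z)=\inf_Z D(z,Z)$. Both are continuous and $\pi$-invariant, and $\nu$ tends to zero in the cusps. Elements of $\Gamma$ supported off $Y$ commute with $\phi$, so their lifts preserve $D$ and $\nu$ exactly.

The open sets $\{D(\cdot,Z)<\eta/3\}$ are pairwise disjoint and are permuted equivariantly. So the image in $\Sigma$ of $\{\nu=0\}$, together with the cusps, has a neighborhood each of whose components has fundamental group carried by a component of $\Sigma\setminus Y$. We may therefore isotope $Y$ off this image. Thus $\{\nu>0\}$ has a $\pi_{\wt Y}$-invariant component, which we call $M(\wt Y,\phi)$. It is unique, since any two such components would contain paths with linked endpoints at infinity.

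We claim that for each $\epsilon>0$ there are $r,R>0$ such that a connected set of $D$-diameter less than $r$ which meets $\{\nu\geq\epsilon\}$ has hyperbolic diameter at most $R$. Suppose not. Since $\{\nu\geq\epsilon\}/\pi$ is compact, passing to a limit gives a point $z_0$ with $\nu(z_0)\geq\epsilon$ and a sequence $z_j\to\xi\in\partial\HH$ with $D(z_0,z_j)=0$. The map $\wt\phi$ preserves the relation $D=0$, so $d(\wt\phi^nz_0,\wt\phi^nz_j)$ is bounded independently of $j$ and $n\in\Z$. The rays from $\wt\phi^nz_0$ to $\wt\phi^n\xi$ then have uniformly bounded $d$-length. Hence $\xi$ is a limit point of some $Z$, and $d(\wt\phi^nz_0,\wt\phi^nZ)$ is bounded. This gives $D(z_0,Z)=0$, a contradiction.

To prove (a), enlarge $K$ to a continuum in $M(\wt Y,\phi)$ containing points $z,\gamma z,\gamma' z$, where $\gamma,\gamma'\in\pi_{\wt Y}$ do not commute. Cover it by finitely many discs of small $D$-diameter. By the claim, the sets $tK$ have uniformly bounded diameter. Since $t$ commutes with $\gamma$ and $\gamma'$, both of these move $tz$ a bounded distance. This confines $tz$ to a compact set.

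For (b), let $Z$ contain $\wt Y'$ and choose $\wt\phi$ trivial on $\wt Y'$. By (a), every $z\in M(\wt Y',\phi')$ has a bounded $\wt\phi$-orbit. So $D(z,Z)=0$, and $z\notin M(\wt Y,\phi)$.
\end{proof}

If $\ell$ is a lift of a closed geodesic, a \emph{line along $\ell$} is the preimage of an essential simple closed curve in the annulus $\HH/\pi_\ell$. It stays a bounded distance from $\ell$. A \emph{$Y$-line} is a line along a boundary geodesic of some $\wt Y$ that lies in some $M(\wt Y,\phi)$. These exist along every boundary geodesic, and small equivariant perturbations of them are again $Y$-lines. By (b), $Y$-lines and $Y'$-lines are disjoint whenever $Y$ and $Y'$ are.

Now let $\Sigma$ and $N$ be as in Theorem \ref{main}, and suppose that $\Gamma$ contains a positive power of each element of $N$. Let $Y$ be a proper subsurface of genus at least $2k$. The elements of $N$ supported in $Y$ restrict to a nontrivial normal subgroup of the pure mapping class group of its interior. Such a subgroup is infinite and irreducible, so it contains a pseudo-Anosov element \cite{Iv}. Conjugation gives a second one with different laminations. In particular, $Y$ is active. We also obtain the following.

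\begin{fact}\label{nofix}
Let $Y$ be as above, let $\ell$ be a boundary geodesic of $\wt Y$, and let $S$ be the open arc at infinity on the side of $\ell$ containing $\wt Y$. Lift the elements of $\Gamma$ supported in $Y$ so that they do not twist along $\ell$ on its other side, that is, by lifting representatives supported in $Y$ to fix $\ell$ pointwise. Then every orbit of this group in $S$ accumulates at both ends of $S$.
\end{fact}

Indeed, a point of $S$ fixed by such a lift of a pseudo-Anosov element is an endpoint of a leaf of one of its laminations \cite{HT}. Distinct minimal laminations have no asymptotic leaves, so the group has no global fixed point in $S$.

We next construct an ordered family of lines. Let $c$ be a separating geodesic whose sides $F_1,F_2$ have genus at least $4k$. Fix an oriented lift $\wt c$, the positive generator $\delta$ of its stabilizer, and the adjacent lifts $\wt F_1,\wt F_2$. For the moment we work on one side $F$.

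A \emph{lifted arc} is a lift of an essential simple arc of $F$ with one endpoint, its \emph{foot}, on $\wt c$. Taking geodesic representatives orthogonal to $c$, we order lifted arcs by their feet. This is also the order at infinity of the boundary lines where they end. Let $\cA$ be the ordered set of lifted nonseparating arcs. A \emph{piece} is a one-holed subsurface of $F$ of genus $k$ which meets $c$ in an interval, also called its foot. We take pieces up to isotopy and define lifted pieces in the same way. Two lifted objects are called \emph{disjoint} if their projections to $F$ have disjoint representatives; they are then ordered by their feet.

For lifted pieces, write $\beta\to\gamma$ if they are disjoint and $\beta<\gamma<\delta\beta$. Let $\prec$ be the transitive closure of this relation. Disjoint pieces with $\beta<\gamma$ satisfy $\beta\prec\gamma$, as one sees by alternating their translates. If $\beta\to\gamma$, there is room for a third piece between them, disjoint from both. So a relation $\beta\prec\gamma$ is witnessed by chains of every sufficiently large length.

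The surgery in the next proof follows Honda--Kazez--Mati\'c \cite{HKM}.

\begin{lemma}\label{arcs}
If $\alpha<\alpha'$ in $\cA$, there is a sequence $\alpha=\alpha_0<\dots<\alpha_n=\alpha'$ in $\cA$ such that the geodesic projections of consecutive terms are equal or disjoint, and have nonseparating union.
\end{lemma}

\begin{proof}
First we find an increasing sequence of essential arcs with consecutive terms disjoint, by induction on the intersection number. Follow $\alpha'$ from its foot until it first meets a lift of the arc underlying $\alpha$. Then follow that lift, on the lower side of $\alpha'$, to the boundary. The resulting path $\zeta$ projects to a simple arc which is disjoint from $\alpha$ and meets $\alpha'$ fewer times than $\alpha$ does. Geodesics orthogonal to the same boundary line do not cross, so $\zeta$ is essential and $\zeta<\alpha'$. The path does not cross the lift $\alpha$, and $\zeta\neq\alpha$ by the count of intersections, so $\alpha<\zeta$. Now continue with the pair $(\zeta,\alpha')$.

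Suppose that a term $\alpha_j$ separates $F$. If its two neighbors are disjoint from each other, delete it. Otherwise they lie in the same complementary component. The other component has positive genus and borders $\wt c$ next to the foot of $\alpha_j$. Replace $\alpha_j$ by a nonseparating arc of that component with its foot there. In this way all terms become nonseparating.

Finally, suppose that two consecutive arcs together separate $F$, so that they are homologous mod $2$. The complementary component just above the foot of the first is not a disc, since the arcs are not parallel. So it contains a closed curve, and an arc from that place to $c$ which crosses the curve once. The mod $2$ class of this arc differs from zero and from that of the two given arcs. Insert it between them.
\end{proof}

Between consecutive terms of such a sequence there is a lifted piece disjoint from both. A piece contains nonseparating arcs, so the order on $\cA$ is dense.

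\begin{lemma}\label{order}
Let $\alpha\leq\alpha'$ in $\cA$. If $\beta<\alpha$ is a lifted piece disjoint from $\alpha$, and $\gamma>\alpha'$ is a lifted piece disjoint from $\alpha'$, then $\beta\prec\gamma$.
\end{lemma}

\begin{proof}
By Lemma \ref{arcs} and the remark after it, we may assume $\alpha=\alpha'$. Cutting $F$ along this arc gives a surface $F'$ of genus at least $3k$ with two boundary circles $C_\pm$. Let $I_-$ and $I_+$ be the intervals of $\wt c$ from the foot of $\alpha$ to the adjacent feet of lifts of the same arc, below and above respectively. Label the circles so that $I_\pm$ projects into $C_\pm$. After inserting one more piece on each side, we may assume that $\beta$ has its foot in $I_-$ and $\gamma$ has its foot in $I_+$.

Consider the graph whose vertices are the pieces of $F'$ with foot in $I_-$, and whose edges record disjointness. It is connected, by Putman's argument \cite{Pu}. To see this, write $F'$ as a boundary connected sum, along $I_-$, of one-holed tori and an annulus. Three consecutive blocks of $k$ tori give a triangle in the graph. Each standard generator of $\Mod(F')$ is supported in two consecutive summands \cite[Section 4.4]{FM}, so fixes a vertex of this triangle. Since $\Mod(F')$ is transitive on vertices, the graph is connected.

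If $\zeta<\zeta'$ are adjacent vertices, we can slide the foot of $\zeta$ downward and around $C_-$ until it reenters $I_-$ above $\zeta'$. The result is $T\zeta$, where $T$ is the twist along $C_-$ with the appropriate sign. Thus $\zeta\prec\zeta'\prec T\zeta\prec T\zeta'$. By connectedness, every vertex $\zeta_-$ satisfies $\beta\prec T^n\zeta_-$ for some $n$. Likewise, for every piece $\zeta_+$ of $F'$ with foot in $I_+$, some twist of $\zeta_+$ along $C_+$ precedes $\gamma$. Choose $\zeta_-$ and $\zeta_+$ disjoint. They remain disjoint after these twists, which take place near different boundary circles. Hence $\beta\prec\gamma$.
\end{proof}

We now use both sides of $c$, with their ordered sets $\cA_1,\cA_2$. A \emph{transversal} is a line along a geodesic that crosses $\wt c$. Its \emph{upper side} is the open side toward the positive end of $\wt c$. A \emph{wall} is a pair $w=(\beta_1,\beta_2)$ of lifted pieces, one on each side. Thicken $c$ to a collar, join the two feet by a narrow straight band in the lifted collar, and project to $\Sigma$. The band and the pieces form an active subsurface $Y_w$ of genus $2k$. The \emph{lines of $w$} are the $Y_w$-lines along the boundary geodesic given by the upper edge of the lifted band. They are transversals.

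If $\beta_i\to\gamma_i$ for $i=1,2$, the corresponding subsurfaces are disjoint. Using chains of equal length, we conclude:
\begin{equation}\label{walls}
\text{if $\beta_1\prec\gamma_1$ and $\beta_2\prec\gamma_2$, all lines of $(\gamma_1,\gamma_2)$ lie above all lines of $(\beta_1,\beta_2)$.}
\end{equation}

Give $\cA_1\times\cA_2$ the product order. A wall $(\beta_1,\beta_2)$ is \emph{over} $p=(p_1,p_2)$ if each $\beta_i$ is disjoint from $p_i$ and above it; \emph{under} is defined similarly. Let $Q(p)$ be the union of the upper sides of the lines of all walls that are over some $p'\geq p$. It contains the lines of every wall over $p$, since these can be pushed down slightly. By Lemma \ref{order} and \eqref{walls}, it misses the lines of every wall under $p$.

Let $G_i$ consist of the lifts, trivial on $\wt F_{3-i}$, of the elements of $\Gamma$ supported in $F_i$. It preserves the order on $\cA_i$ and acts trivially on $\cA_{3-i}$. The groups $G_1$, $G_2$ and $\langle\delta\rangle$ commute with each other. Let $G$ be the group they generate. The following properties hold.

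\begin{enumerate}
\item[(Q1)] $Q(p)$ is a nonempty union of upper sides of transversals and misses some transversal. Also $hQ(p)=Q(hp)$ for $h\in G$.
\item[(Q2)] If $p\leq p'$, then $Q(p')\subset Q(p)$. If both coordinates increase strictly, then $\overline{Q(p')}\subset Q(p)$.
\item[(Q3)] Every $G_i$-orbit in $\cA_i$ is unbounded in both directions.
\item[(Q4)] If a $G_i$-invariant partition of $\cA_i$ into intervals has a class with more than one element, then that class contains both $\alpha$ and $\delta\alpha$ for some $\alpha$.
\end{enumerate}

The first property and the first half of the second are immediate. For the second half, apply Lemma \ref{arcs} in each coordinate and take a piece between the first two arcs. This gives a wall over $p$ and under some $p''\leq p'$. Any of its lines has its closed upper side contained in $Q(p)$ and containing $Q(p')$. Property (Q3) is Fact \ref{nofix} for $F_i$.

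For (Q4), choose $\alpha$ in the interior of the class, and use the notation of Lemma \ref{order}. The arc lies in the pair of pants bounded by $c$ and the geodesics isotopic to $C_\pm$. Every lifted arc with foot in the interior of $I_+$ leaves this pair of pants through the same lift of $C_+$, because it is simple. By Fact \ref{nofix} for $F'$, the stabilizer of $\alpha$ in $G_i$ moves any such arc past any other. This stabilizer preserves the class, so the class contains all elements of $\cA_i$ with foot in the interior of $I_+$, and likewise of $I_-$. These make up one period of $\delta$, less its endpoints. Repeating the argument with a different underlying arc in the class gives a period with different endpoints, and (Q4) follows.

We can now prove the uniform bound on orbits. Choose active subsurfaces $Y_i\subset F_i$ having $c$ as a boundary component, and $Y_i$-lines $\kappa_i$ along $\wt c$. Let $X_i$ be the closure of $G\kappa_i$.

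\begin{lemma}\label{uniform}
The sets $X_1$ and $X_2$ are disjoint. The $G_2$-orbit of each point of $X_1$ lies between two transversals, and so does the $G_1$-orbit of each point of $X_2$.
\end{lemma}

\begin{proof}
Fix $o\in\cA_1\times\cA_2$. By (Q1), any bounded set lies in $Q(\delta^{-j}o)\setminus Q(\delta^jo)$ for large $j$. By Lemma \ref{regions}(a), this applies to the $G_2$-orbit of a fundamental segment of $\kappa_1$. Then (Q2) and (Q3) show that each point $z$ of the segment satisfies
\begin{equation}\label{between}
z\in Q(\delta^{-j}o_1,\alpha)\quad\text{and}\quad z\notin Q(\delta^{j}o_1,\alpha)\qquad\text{for all }\alpha\in\cA_2 .
\end{equation}
With $C=2j$, it follows that for all $p$ and $q$,
\begin{equation}\label{width}
z\in Q(p)\ \text{ and }\ q_1\leq\delta^{-C}p_1\quad\Longrightarrow\quad z\in Q(q).
\end{equation}
Condition \eqref{width} is $G$-invariant, because $G$ preserves the orders and commutes with $\delta$. It therefore holds on all of $G\kappa_1$ with the same $C$.

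Now let $K\subset\HH$ be compact. By \eqref{width}, there is a single $j$ for which \eqref{between} holds throughout $K\cap G\kappa_1$. The $G_2$-orbit of this set lies in $Q(\delta^{-j}o)\setminus Q(\delta^jo)$. Taking closures proves the assertion about $X_1$, and the one about $X_2$ is symmetric. Moreover, for large $j$ the set $K\cap G\kappa_1$ lies in $Q(\delta^{-j}o_1,\delta^{j+1}o_2)$, whereas $K\cap G\kappa_2$ misses $Q(\delta^{-j-1}o_1,\delta^{j}o_2)$. By (Q2), their closures are disjoint.
\end{proof}

Every translate of $\kappa_1$ lies on the $\wt F_1$ side of every translate of $\kappa_2$. This is because it lies in a connected set $M(\wt Y,\phi)$ which misses the latter line and extends arbitrarily far on that side. Let $O_i$ be the union of the open $\wt F_i$ sides of the $G$-translates of $\kappa_i$. These two sets are disjoint and $\partial O_i\subset X_i$, so their closures are disjoint.

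In the annulus $\HH/\langle\delta\rangle$, exactly one complementary component of the two closures separates them, and it is an open annulus. Its preimage $A$ is a $G$-invariant open strip lying between $\kappa_1$ and $\kappa_2$. The complement of $A$ has two components $E_i\supset O_i$, with $\partial E_i\subset X_i$. The prime end compactification \cite{Po} of $A/\langle\delta\rangle$ is a closed annulus. Lifting it attaches to $A$ two lines $L_1,L_2$, facing $E_1$ and $E_2$. The group $G$ acts on each by increasing homeomorphisms, with $\delta$ acting as a positive translation. We use the following theorem.

\begin{theorem}[Hern\'andez-Corbato \cite{HC}]\label{hc}
Let $h$ be a homeomorphism of a closed annulus, isotopic to the identity, and let $E$ be a closed invariant set whose complement is a half-open annulus. Fix a lift of $h$. If an accessible point of $E$ has forward and backward rotation numbers which exist and agree, then they equal the prime end rotation number of that lift.
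\end{theorem}

Apply this to $\HH/\langle\delta\rangle$ compactified by its two circles at infinity, with $E$ the closure of the image of $E_1$. The invariant set $\partial E_1$ lies within bounded distance of $\wt c$, so its points have bounded $G_2$-orbits by Lemma \ref{uniform}. Every $h\in G_2$ thus has translation number zero on $L_1$, and so $\delta^{-1}x<hx<\delta x$ for all $x\in L_1$. Taking the supremum of an orbit, we find that \emph{$G_2$ fixes a prime end in $L_1$}. Similarly $G_1$ fixes a prime end in $L_2$.

\begin{lemma}\label{cross}
Let $\sigma$ and $\tau$ be transversals. Suppose that $\sigma$ misses $Q(p)$ and $\tau\subset Q(p')$, where $p_1<p_1'$. Suppose also that $\tau$ misses $Q(q)$ and $\sigma\subset Q(q')$, where $q_2<q_2'$. Then $\sigma$ and $\tau$ meet in $A$.
\end{lemma}

\begin{proof}
Orient a transversal $\omega$ from $E_1$ toward $E_2$. Take its first point in $E_2$, and its last point in $E_1$ before that. The arc between them is a crosscut of $A$, and lands at prime ends $x_i(\omega)\in L_i$. These depend equivariantly on $\omega$.

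If $\omega'$ lies above $\omega$, then $x_i(\omega)\leq x_i(\omega')$ for both $i$. Indeed, their initial rays up to $E_2$ are disjoint arcs in the simply connected domain $\HH\setminus E_2$, so they arrive at $L_2$ in the order in which they start. The two crosscuts are terminal segments of these rays, and therefore occur in the same order in $A$.

For $r\in\cA_1\times\cA_2$, let $x_i(r)$ be the supremum of $x_i(\omega)$ over the transversals that miss $Q(r)$. By (Q1), this is finite and is at most $x_i(\omega')$ for every transversal $\omega'\subset Q(r)$. The function $r\mapsto x_i(r)$ is equivariant and weakly increasing.

Partition $L_1$ into the individual fixed points of $G_2$ and the complementary open intervals. By (Q3), for each $\alpha\in\cA_1$ all the points $x_1(\alpha,\cdot)$ lie in one member $J(\alpha)$ of this partition. The map $J$ is weakly increasing and $G$-equivariant. Since $G_2$ has a fixed point, and its fixed set is $\delta$-invariant, we have $J(\delta\alpha)\neq J(\alpha)$. Applying (Q4) to the fibers of $J$ shows that $J$ is injective. Therefore
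\[
x_1(\sigma)\leq x_1(p)<x_1(p')\leq x_1(\tau).
\]
In the same way $x_2(\tau)<x_2(\sigma)$. The crosscuts of $\sigma$ and $\tau$ have linked endpoints, so they meet.
\end{proof}

It remains to choose a configuration in which $A$ wanders. Build $\Sigma$ from the sphere $\R^2\cup\{\infty\}$ by replacing a small disc around each of the eight points
\[
(\pm1,\pm1),\qquad(\pm5,\pm\tfrac12)
\]
with a one-holed surface of genus $k$, which we call a \emph{block}. Put the remaining $g-8k$ handles near $(10,10)$. Let $c$ be the horizontal axis, oriented to the right, with $F_1$ below it and $F_2$ above it. Let $m$ be the vertical axis, oriented upward. Both curves have genus at least $4k$ on each side, so each has its own system of walls. We take all lifts starting from one fixed lift of the origin.

The diagonal segment from $(-1,-1)$ to $(1,1)$, with its two blocks, defines a wall $s=(\beta_1,\gamma_2)$ for $c$. The other diagonal defines a wall $t=(\gamma_1,\beta_2)$. Here $\beta_i<\gamma_i$, and we can place between them two elements of $\cA_i$ disjoint from both. Thus every line $\sigma$ of $s$ and every line $\tau$ of $t$ satisfy the hypotheses of Lemma \ref{cross}.

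The horizontal segments at heights $-\frac12$ and $\frac12$ joining the outer blocks define walls $a=(a_-,a_+)$ and $b=(b_-,b_+)$ for $m$, with $a_\pm\to b_\pm$. To construct $A$, take $Y_1$ to be the complement of $Y_a$ in $F_1$, and $Y_2$ the complement of $Y_b$ in $F_2$. Both have genus at least $2k$. By Lemma \ref{regions}(b), the lines of $a$ lie below $\kappa_1$ and those of $b$ lie above $\kappa_2$. So $A$ lies between any line of $a$ and any line of $b$.

Let $W_\pm$ be the subsurface of genus $2k$ bounded by the unit circle about $(\pm5,0)$. Choose lifted nonseparating arcs $\alpha_\pm<a_\pm$ and $\alpha'_\pm>b_\pm$ for $m$, disjoint from $a_\pm$ and $b_\pm$ respectively, which run parallel to the horizontal segments into $W_\pm$. By Fact \ref{nofix}, some element of $\Gamma$ supported in $W_\pm$ has a lift $f_\pm$, trivial on the complementary region containing our lift of the origin, with $f_\pm\alpha_\pm\geq\alpha'_\pm$. Lemma \ref{order} gives $b_\pm\prec f_\pm a_\pm$. Put $f=f_-f_+$. By \eqref{walls}, the lines of the walls
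\[
\dots,\ a,\ b,\ fa,\ fb,\ f^2a,\ \dots
\]
occur in this order. The strips $f^jA$, $j\in\Z$, are therefore pairwise disjoint.

On the other hand, $W_\pm$ is disjoint from $Y_s\cup Y_t$, so $f$ permutes the lines of $s$ and permutes the lines of $t$. Choose lines $\sigma$ of $s$ and $\tau$ of $t$ in general position. They follow geodesics with no common endpoint, so $\sigma\cap\tau$ is finite. But Lemma \ref{cross}, applied to $f^{-j}\sigma$ and $f^{-j}\tau$, shows that $\sigma\cap\tau$ meets every strip $f^jA$. This contradiction proves Theorem \ref{main}. \hfill$\square$

\section{Necessity of the hypotheses}\label{sharp}

We give two examples, both drawn from known theorems. The first shows that Theorem \ref{main} fails without a condition on supports.

\begin{example}
Dahmani--Guirardel--Osin \cite{DGO} showed that a suitable power of any pseudo-Anosov element of $\Mod(\Sigma)$ has free normal closure. Choosing arbitrary representatives of a free basis realizes this nontrivial normal subgroup.
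\end{example}

The proof used normality only to find two pseudo-Anosov elements with different laminations on every subsurface of genus at least $2k$. It matters that there are infinitely many such subsurfaces.

\begin{example}
Take any finite collection of distinct simple closed geodesics. By Koberda's theorem \cite{Ko}, sufficiently high powers of the twists about them generate a group whose only defining relations say that twists about disjoint curves commute. Representatives supported in thin annuli about the geodesics satisfy these relations, so the group is realizable. Given any finite list of subsurfaces of genus at least $2k$, we may include a filling pair of curves for each. The resulting realizable group has the required pseudo-Anosov elements on every subsurface in the list.
\end{example}

\section{Pure braid groups}\label{braids}

Lemma \ref{regions} was proved for punctured surfaces. Given that lemma, the proofs of Lemmas \ref{uniform} and \ref{cross} and the construction of $A$ use only (Q1)--(Q4). To work in genus zero we therefore need only a new supply of walls, which comes from the Farey graph.

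\begin{fact}[see {\cite[Chapter 2]{FM}}]\label{farey}
View a four-holed sphere as $(\R^2/2\Z^2)/\pm1$ with its four corners blown up, and let $c$ be one boundary circle. The lifts starting on $\wt c$ of the simple arcs from $c$ to the other circles correspond, in order, to the numbers $\theta\in\R$ for which $e^{i\pi\theta}$ is a rational direction, and $\delta$ acts by $\theta\mapsto\theta+1$. Farey neighbors give disjoint arcs ending on different circles. A nontrivial power of the twist about the closed curve of direction $\theta$ acts as a lift of a parabolic transformation, with fixed set $\theta+\Z$.
\end{fact}

\begin{braidthm}
For $n\geq 11$, no finite index subgroup of the pure braid group $P_n$ is realizable by homeomorphisms of the disc with $n$ marked points.
\end{braidthm}

\begin{proof}
The group $P_n$ is the product of its center and the pure mapping class group of the sphere $\Sigma$ with $n+1\geq12$ punctures. Restricting to the interior of the disc, it suffices to rule out a realization of a finite index subgroup $\Gamma$ of the second factor. Such a $\Gamma$ contains a power of every Dehn twist, and every subsurface with at least four boundary circles is active. Here we remove small neighborhoods of the punctures to make subsurfaces compact.

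Consider a curve with three disjoint discs chosen on each side, which we call \emph{corners}. Suppose that each corner contains a puncture, that the corners together contain all the punctures, and that on one side each corner contains at least two. Redefine a piece to be a corner joined to the curve by a band which avoids the other corners. Let $\cA_i$ be the set of lifted pieces on side $i$, ordered as in Fact \ref{farey}. Any $\theta<\theta'$ are joined by an increasing sequence of Farey neighbors, and inserting mediants gives such sequences of every large length. So $\prec$ coincides with $<$. The subsurface of a wall encloses at least three punctures, so it is active, and \eqref{walls} holds.

Let $Q(p)$ be the union of the upper sides of the lines of all walls $p'\geq p$. Let $G_i$ be generated by the lifts, trivial on the opposite side, of the twist powers in $\Gamma$ about nonperipheral curves of the four-holed sphere on side $i$. Properties (Q1) and (Q2) follow from \eqref{walls}. Property (Q3) holds because two parabolics with different directions have no common fixed point. For (Q4), if $\theta$ is interior to a class, then the parabolic fixing $\theta$ preserves that class, which must therefore contain $\cA_i\cap(\theta-1,\theta+1)$.

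Now use the configuration at the end of Section 2, with punctured discs as blocks. Put at least two punctures in each of the blocks at $(\pm1,-1)$ and $(-5,\pm\frac12)$, and one in each of the other four. On each side of $c$, the corners are the two inner blocks and a disc which contains the two outer blocks and avoids the diagonal segments. On each side of $m$, the corners are the two outer blocks and a disc which contains the two inner blocks and avoids $W_\pm$ and the horizontal segments.

As before, every line of $s$ meets every line of $t$ inside a strip $A$ which lies between the lines of $a$ and those of $b$. The pieces $a_\pm$ and $b_\pm$ lie between the same two consecutive fixed points of the twist about $\partial W_\pm$. So a suitable power of this twist lies in $\Gamma$ and has a lift $f_\pm$ with $b_\pm\prec f_\pm a_\pm$. The map $f=f_-f_+$ then preserves the families of lines of $s$ and of $t$, while the strips $f^jA$ are pairwise disjoint. This gives the same contradiction.
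\end{proof}

\begin{thebibliography}{HKM}

\bibitem[BM]{BM} T. Brendle and D. Margalit, \emph{Normal subgroups of mapping class groups and the metaconjecture of Ivanov}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Ca]{Ca} D. Calegari, \emph{Circular groups, planar groups, and the Euler class}, Geom. Topol. Monogr. 7 (2004).

\bibitem[Ch1]{Ch1} L. Chen, \emph{On the non-realizability of braid groups by homeomorphisms}, arXiv:1808.08248.

\bibitem[Ch2]{Ch2} L. Chen, \emph{Non-realizability of the pure braid group as area-preserving homeomorphisms}, arXiv:2002.10918.

\bibitem[CM]{CM} L. Chen and V. Markovic, \emph{Non-realizability of the Torelli group as area-preserving homeomorphisms}, arXiv:1904.09490.

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

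\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fa]{Fa} A. Fathi, \emph{Homotopical stability of pseudo-Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[Ha]{Ha} M. Handel, \emph{Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[HT]{HT} M. Handel and W. Thurston, \emph{New proofs of some results of Nielsen}, Adv. Math. 56 (1985).

\bibitem[HC]{HC} L. Hern\'andez-Corbato, \emph{Accessible points rotate as prime ends in backward or forward time}, arXiv:1612.07402.

\bibitem[HKM]{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem[Iv]{Iv} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

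\bibitem[Ke]{Ke} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).

\bibitem[Ko]{Ko} T. Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. 22 (2012).

\bibitem[Ma]{Ma} K. Mann, \emph{Bounded orbits and global fixed points for groups acting on the plane}, arXiv:1103.5060.

\bibitem[MT]{MT} K. Mann and B. Tshishiku, \emph{Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem[Mk]{Mk} V. Markovic, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).

\bibitem[MS]{MS} V. Markovic and D. \v{S}ari\'c, \emph{The mapping class group cannot be realized by homeomorphisms}, arXiv:0807.0182.

\bibitem[Mo]{Mo} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[Po]{Po} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

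\bibitem[Pu]{Pu} A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. 54 (2008).

\end{thebibliography}

\end{document}
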